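\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{defi}{Definition}[subsection]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{rem}[defi]{Remark}
\newtheorem{conv}[defi]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Threshold Density of the Abelian Sandpile Model\\ on Randomly Rooted Graphs and Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Abelian sandpile model has two natural critical densities: the stationary density of the model with a sink, and the threshold density at which the model without a sink ceases to stabilize. They were long believed to coincide. After simulations contradicted this, Poghosyan, Poghosyan, Priezzhev and Ruelle conjectured that they agree in the limit where the initial height $h$ tends to $-\infty$. Levine proved this for each fixed finite graph. The question remained open in the thermodynamic limit, where the volume tends to infinity first.

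We settle it in the affirmative. The two densities differ by at most $Ce^{-c|h|}$, uniformly over all finite graphs of bounded degree, and an exponential rate is best possible. The same bound holds for the stabilizability threshold of the infinite lattice $\Z^d$, $d\geq2$; on $\Z^2$ this threshold therefore tends to $17/8$. We also exhibit a family of i.i.d.\ initial conditions for which the transition takes place exactly at the stationary density.
\end{abstract}

\noindent\emph{\textbf{keywords:}} Abelian sandpile model, fixed-energy sandpile, threshold density, random weak limits of graphs, cactus, uniform spanning tree.

\noindent\emph{\textbf{2020 Mathematics Subject Classification:}} Primary: 60K35; Secondary: 82C22, 05C31.

\section{Introduction}

In the \emph{sandpile model} of Bak, Tang and Wiesenfeld \cite{BTW}, a vertex of a graph holding at least as many chips as its degree fires, sending one chip along each incident edge. If chips are dropped at random and can escape through a sink, the number of chips per vertex settles at the \textbf{stationary density} $\zeta_s$. On the square lattice $\zeta_s=17/8$ \cite{PPR}, \cite{KW}. If there is no sink, the accumulated chips eventually make the firing go on forever. The mean number of chips per vertex at that moment is the \textbf{threshold density} $\zeta_\tau$.

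Dickman, Mu\~noz, Vespignani and Zapperi \cite{DMVZ} explained self-organized criticality by asserting that the first model drives itself to the phase transition of the second. This leads to the \emph{density conjecture} $\zeta_\tau=\zeta_s$. Its analogue for activated random walk on $\Z$ is true \cite{HJJ}. For the sandpile, however, Fey, Levine and Wilson \cite{FLW} disproved it on several families of graphs, and measured $\zeta_\tau\approx2.125288$ on large, initially empty, square tori.

On the basis of further simulations on large square lattices, Poghosyan, Poghosyan, Priezzhev and Ruelle \cite{PPPR} attributed the discrepancy to a memory of the initial height $h$. Their conjecture, in the form recorded in \cite{Lev}, is that $\zeta_\tau\to\zeta_s$ as $h\to-\infty$. Levine \cite{Lev} proved it on every fixed finite graph. His argument needs the whole system to reach equilibrium, and on the $m\times m$ torus this takes about $\log m$ chips per vertex \cite{HJL}. It therefore says nothing about the regime of the simulations, in which $h$ is fixed and $m\to\infty$.

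On the infinite lattice $\Z^d$, an i.i.d.\ configuration of nonnegative heights stabilizes if its mean is below $d$, and does not if its mean is above $2d-1$ \cite{FMR}. For $d=2$, Hough, Jerison and Levine \cite{HJL} improved the second bound slightly for non-constant laws. Between these bounds the mean alone does not decide the question \cite{FMR}, \cite{FLP}, and we know of no earlier theorem relating the transition to $\zeta_s$.

\medskip

In this paper we prove the conjecture in the thermodynamic limit. We show that $|\zeta_\tau-\zeta_s|\leq Ce^{-c|h|}$ on every finite connected graph, with constants depending only on the maximal degree (Theorem \ref{Main}). The conjecture thus holds along every sequence of graphs of bounded degree that has a \textbf{random weak limit}, and in particular on the tori of every dimension (Corollary \ref{RWL}).

On $\Z^d$ we show that an i.i.d.\ configuration with a sufficiently spread out law has its transition close to $\zeta_s$ (Theorem \ref{Lattice}). This gives the conjecture in infinite volume (Corollary \ref{Poisson}), and a family of laws for which the original density conjecture holds exactly (Corollary \ref{Exact}). We do not prove that, for fixed $h$, the threshold densities of the tori converge. Our bounds apply to all their limit points.

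\medskip

A simple special case is that of \emph{cacti}, treated by Matter and Nagnibeda \cite{MN} in order to compute avalanche exponents. A uniform recurrent configuration splits into independent configurations on the blocks of the graph, and on a cycle $\gamma$ exactly one of the $|\gamma|$ recurrent configurations carries an extra chip. The number of chips on a cactus is therefore a constant plus a sum of independent Bernoulli variables. Its large deviations are exponentially unlikely in the volume. This is useful far from equilibrium: we show that, long before mixing, the law of the configuration has density at most $e^{\kappa\cdot\mathrm{volume}}$ with respect to the stationary law, with $\kappa$ small.

The main work is to prove such a large deviation bound on graphs without cut vertices. We use the fundamental cycles of a uniform spanning tree. Like the cycles of a cactus, each of them contributes a Bernoulli variable of mean $1/|\gamma|$, but they overlap, and we control the overlaps by a surgery on the tree (Lemma \ref{Overlap}). On $\Z^d$ we use the factorization over blocks, after merging a sparse grid with the sink.

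Several tools are borrowed. The stabilizability criterion of Lemma \ref{Criterion} is Levine's \cite{Lev}. Counting characters of the sandpile group through their integer Laplacians comes from \cite{JLP} and \cite{HJL}. We also use Merino's theorem \cite{Mer} and the concentration inequality of Pemantle and Peres \cite{PP}. The descent through scales in Subsection \ref{Descent} is modelled on the non-degeneracy argument for the obstacle problem \cite{Caf}.

\medskip

We proceed in the following order. Section \ref{ASM} defines the two densities, examines them on cacti, and proves the bound on the law before mixing. Section \ref{Weight} establishes concentration of the number of chips on arbitrary graphs. Section \ref{Threshold} deduces the conjecture for finite graphs and their random weak limits. Section \ref{Zd} treats the infinite lattice.

\section{Abelian Sandpile Model with and without Dissipation}\label{ASM}

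\subsection{Chip-firing and recurrent configurations}

Let $\Gamma=(V,E)$ be a finite connected graph with $n\geq2$ vertices. We allow multiple edges but no loops. (Erasing a loop together with two chips at its vertex does not change the game.) Write $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$, where neighbours are counted with multiplicity.

A \textbf{configuration} is a function $s:V\to\Z$, and $|s|:=\sum_xs(x)$. It is \textbf{stable} at $x$ if $s(x)<\deg(x)$. Otherwise $x$ may be \textbf{fired}, which replaces $s$ by $s+\Delta\delta_x$. We call $s$ \textbf{stabilizable} if some finite sequence of firings makes it stable everywhere. The following least action principle \cite{FLP} holds on any locally finite graph.

\begin{lem}\label{LAP}
Let $A\subset V$, and let $v:V\to\Z_{\geq0}$ be such that $s+\Delta v$ is stable on $A$. Consider a sequence of firings from $s$ in which each vertex $y\notin A$ adjacent to $A$ fires at most $v(y)$ times. Then each $x\in A$ fires at most $v(x)$ times.
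\end{lem}

\begin{proof}
Otherwise, consider the first firing that exceeds $v$ at a vertex $x\in A$. Just before it, $x$ holds at most $s(x)+\Delta v(x)<\deg(x)$ chips, so it cannot fire.
\end{proof}

Adding a constant to $v$ does not change $\Delta v$. Hence, on a finite graph, $s$ is stabilizable if and only if $s+\Delta v$ is stable for some $v\in\Z^V$, and in that case every sequence of firings is finite. In particular, stabilizability is preserved by removing chips and by adding an element of $\Delta\Z^V$.

Now fix a \textbf{sink} $p$, which absorbs chips, and put $V_0=V\setminus\{p\}$. We recall some facts due to Dhar \cite{Dhar}; see also \cite{Jar}. A stable configuration $\eta$ on $V_0$ is \textbf{recurrent} if there is no non-empty $A\subset V_0$ with $\eta(x)<\deg_A(x)$ for all $x\in A$, where $\deg_A$ is the degree in the subgraph induced by $A$. Equivalently, $\eta$ passes the \textbf{burning test}: after $p$ is fired, every other vertex can be fired once, and this restores $\eta$. The set $\mathcal R_\Gamma$ of recurrent configurations contains exactly one element of each class of the \textbf{critical group}
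\[
K(\Gamma)=\Z^{V_0}\big/\{(\Delta u)|_{V_0}:\ u\in\Z^V,\ u(p)=0\}.
\]
The stationary law of the model with a sink is the uniform measure $\mu$ on $\mathcal R_\Gamma$. We write $\eta_s$ for the recurrent configuration in the class of $s|_{V_0}$.

\subsection{Stationary density and threshold density}

\begin{defi}
The weight of $\eta\in\mathcal R_\Gamma$ is $M(\eta)=\deg(p)+\sum_{x\in V_0}\eta(x)$. The stationary density is $\zeta_s(\Gamma)=\EE_\mu M/n$.
\end{defi}

\begin{defi}
Given a configuration $s_0$, let $s_k=s_{k-1}+\delta_{X_k}$, where $X_1,X_2,\dots$ are independent uniform vertices. Let $\tau$ be the least $k$ such that $s_k$ is not stabilizable. The threshold density is $\zeta_\tau(\Gamma,s_0)=\EE|s_\tau|/n$. We write $\zeta_\tau(\Gamma,h)$ when $s_0\equiv h$.
\end{defi}

\begin{lem}\label{Criterion}\emph{\cite{Lev}}
A configuration $s$ is stabilizable if and only if $|s|<M(\eta_s)$.
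\end{lem}

\begin{proof}
After adding an element of $\Delta\Z^V$, we may assume that $s=\eta_s$ on $V_0$. Then $s(p)-\deg(p)=|s|-M(\eta_s)$. If this is negative, $s$ is stable. If not, $p$ can fire, and the burning test gives a sequence of firings leading back to $s$, which can be repeated forever.
\end{proof}

\subsection{The two densities on cacti}\label{Cacti}

A \textbf{cactus} is a connected graph whose blocks are cycles or single edges. By \cite[Subsections 2.3 and 2.4]{MN}, a configuration is recurrent if and only if it is recurrent on each block. Here the vertex of the block closest to $p$ serves as its sink, and each other vertex gives up one chip for each of its edges outside the block. A single edge has one recurrent configuration. A cycle $\gamma$ has $|\gamma|$ of them: the constant $1$, and those obtained from it by removing one chip. Hence, under $\mu$,
\begin{equation}\label{eqCactus}
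M=|E|+\sum_{\gamma}B_\gamma,
\end{equation}
where the sum runs over the cycles and the $B_\gamma$ are independent Bernoulli variables of mean $1/|\gamma|$.

The following variant of the examples in \cite{FLW} shows that the error in our main theorem cannot be smaller than exponential.

\begin{prop}\label{Comb}
Let $\Gamma_N$ be a path on $N$ vertices, each joined by a double edge to a pendant vertex of its own. Then $\zeta_s(\Gamma_N)\to7/4$. For each integer $h\leq0$, $\zeta_\tau(\Gamma_N,h)$ converges to the solution $\zeta\geq0$ of
\[
\zeta=\tfrac74-\tfrac14(-1)^he^{-2(\zeta-h)}.
\]
\end{prop}

\begin{proof}
Take $p$ on the path. Firings preserve the parity of the number of chips at a pendant vertex. By the description above, $M(\eta_s)$ equals $3N-1$ plus the number of pendant vertices at which $s$ is odd. The first claim follows from \eqref{eqCactus}.

If $|s_k|/n\to\zeta$, the numbers of chips added at two given vertices converge to independent Poisson variables of mean $\zeta-h$. So $M(\eta_{s_k})/n$ converges in probability to the right-hand side of the equation. That expression has slope at most $1/2$ in $\zeta\geq0$, and Lemma \ref{Criterion} gives the second claim.
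\end{proof}

\subsection{The law of the recurrent representative before mixing}

\begin{lem}\label{Fourier}
Let $0<\beta\leq1$, and assume one of the following.
\begin{enumerate}
\item The vertices of $V_0$ have degree at most $D$, the heights $s(x)$, $x\in V_0$, are independent, and $|\EE e^{2\pi i\theta s(x)}|\leq\beta$ for $1/(2D)\leq|\theta|\leq1/2$.
\item All vertices have degree at most $D$, $s=s_k$ with $s_0$ arbitrary and $k\geq tn$, and $\beta=e^{-2t/D^2}$.
\end{enumerate}
Put $\kappa=2D\beta^{1/(D+1)}$. Then, for every $\mathcal A\subset\mathcal R_\Gamma$,
\[
|\PP(\eta_s\in\mathcal A)-\mu(\mathcal A)|\leq(e^{\kappa n}-1)\,\mu(\mathcal A).
\]
\end{lem}

\begin{proof}
By Fourier inversion on $K(\Gamma)$, it suffices to show that $\sum_\chi|\EE\chi(s)|\leq e^{\kappa n}$, the sum running over all characters. A character has the form $\chi(s)=\exp(2\pi i\sum_x\theta(x)s(x))$, where $\theta(p)=0$ and $\Delta\theta$ is an integer on $V_0$. It is then an integer at $p$ too, since $\sum_V\Delta\theta=0$.

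In the first case, choose $\theta$ with values in $[-\frac12,\frac12]$ and let $f=(\Delta\theta)|_{V_0}$. Let $N(\theta)$ be the number of vertices with $|\theta(x)|\geq1/(2D)$. By independence, $|\EE\chi(s)|\leq\beta^{N(\theta)}$.

In the second case, $|\EE\chi(s)|=|\lambda|^k$ with $\lambda=\frac1n\sum_{x\in V}e^{2\pi i\theta(x)}$. Subtract a constant from $\theta$ so that $\lambda\geq0$, reduce the values modulo $1$ to $[-\frac12,\frac12]$, and let $f=\Delta\theta\in\Z^V$ for this new $\theta$. Since $\cos2\pi a\leq1-8a^2$ for $|a|\leq\frac12$,
\[
|\EE\chi(s)|\leq\exp\Big(-8t\sum_x\theta(x)^2\Big)\leq\beta^{N(\theta)}.
\]

In both cases $f$ determines $\chi$ and takes values in $\{-D,\dots,D\}$. If $f(x)\neq0$, then $|\theta|\geq1/(2D)$ at $x$ or at a neighbour of $x$. Hence $N(\theta)\geq|\mathrm{supp}f|/(D+1)$, and
\[
\sum_\chi|\EE\chi(s)|\leq\sum_f\beta^{|\mathrm{supp}f|/(D+1)}\leq(1+\kappa)^n.\qedhere
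\]
\end{proof}

\section{Weight of Recurrent Configurations on Arbitrary Graphs}\label{Weight}

\subsection{Fundamental cycles in place of blocks}

\begin{conv}\rm
In this section every vertex other than $p$ has degree at most $D$, so that $|E|\leq Dn$. The degree of $p$ is arbitrary. Here and in Section \ref{Threshold}, $C$ and $c$ denote positive constants that depend only on $D$ and may change from line to line.
\end{conv}

\begin{thm}\label{Conc}
For every $0<\eps\leq1$,
\[
\mu\big(|M-\EE_\mu M|\geq\eps n\big)\leq C\exp(-c\,\eps^{17}n).
\]
\end{thm}

We first extend \eqref{eqCactus}. Let $T$ be a uniform spanning tree of $\Gamma$. For $f\in E\setminus T$, the \textbf{fundamental cycle} $\gamma_f$ is the unique cycle of $T\cup\{f\}$. Let $(U_e)_{e\in E}$ be independent uniform labels in $[0,1]$, independent of $T$. Let $B_f$ be the indicator that $f$ has the smallest label on $\gamma_f$. Given $T$, it is a Bernoulli variable of mean $1/|\gamma_f|$.

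\begin{prop}\label{Activity}
Under $\mu$, $M-|E|$ has the law of $X:=\sum_{f\notin T}B_f$.
\end{prop}

\begin{proof}
Merino's theorem \cite{Mer} states that $\sum_{\eta\in\mathcal R_\Gamma}y^{M(\eta)-|E|}$ is the Tutte polynomial of $\Gamma$ evaluated at $(1,y)$. By \cite{Tut}, for any total order on $E$ this evaluation equals $\sum_Ty^{a(T)}$, where $a(T)$ counts the edges $f\notin T$ that are smallest on $\gamma_f$. Apply this to the order given by the labels.
\end{proof}

In particular, $\zeta_s(\Gamma)$ does not depend on $p$, and we recover a known formula (compare \cite{LP}, \cite{KaW}):
\begin{equation}\label{eqMean}
n\,\zeta_s(\Gamma)=|E|+\EE\sum_{f\notin T}\frac1{|\gamma_f|}.
\end{equation}

\subsection{Overlaps between fundamental cycles}

Root $T$ at $p$, and count each vertex among its own descendants. Fix an integer $R\geq1$.

\begin{defi}
An exit of a vertex $v\neq p$ is an oriented edge $(x,y)$ of $E\setminus T$ such that $x$ is a descendant of $v$ at tree distance less than $R$ from $v$, and $y$ is not a descendant of $v$. For $f\notin T$, let $P_f$ consist of the edges joining $v$ to its parent, for all $v$ having an orientation of $f$ as an exit.
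\end{defi}

In other words, $P_f$ is obtained by climbing from each endpoint of $f$ towards their common ancestor for at most $R$ steps. Thus $P_f\subset\gamma_f\setminus\{f\}$, with equality if $|\gamma_f|\leq R$. If $|\gamma_f|>R$, then $|P_f|\geq R$.

On a cactus the sets $P_f$ are disjoint. The next lemma is the substitute for this property.

\begin{lem}\label{Overlap}
Let $0<\eps\leq1$, and let $K\geq2000D^7R^6/\eps$ be an integer. With probability at least $1-2\exp(-\eps n/(2DK^2R))$, one can discard at most $\eps n$ edges of $E\setminus T$ so that each edge of $T$ lies in $P_f$ for fewer than $2K$ of the remaining edges $f$.
\end{lem}

\begin{proof}
Fix a numbering of $V$. List the vertices in the order of their first visit by a depth-first search of $T$, exploring children either by increasing or by decreasing number. This gives two orders on $V$. If $y$ is not a descendant of $x$, then $y$ precedes $x$ in at least one of them.

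Fix one of the two orders and denote it by $<$. Call an oriented edge $(x,y)$ of $E\setminus T$ \emph{backward} if $y<x$. The descendants of $v$ form an interval beginning at $v$. Therefore
\begin{equation}\label{eqBack}
y<v\quad\text{for every backward exit $(x,y)$ of $v$.}
\end{equation}
Put $j=\lceil\eps n/(2DK^2R)\rceil$. We show that, with probability at least $1-e^{-j}$, one can discard at most $\eps n/2$ backward edges so that each vertex keeps fewer than $K$ backward exits. Doing this for both orders proves the lemma.

\smallskip
\emph{Step 1: a greedy procedure.} As long as some vertex has at least $K$ remaining backward exits, choose a deepest such vertex $v$. Choose $K$ of these exits, and let $S$ be the vertex set of the union of the tree paths from their tails to $v$. We call $v$ together with the $K$ exits a \emph{fan}, and $S$ its \emph{support}. Discard all remaining backward exits of all vertices of $S$. Choices are made by a fixed deterministic rule.

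Every exit of $v$ either starts at $v$ or is an exit of a child of $v$. So each vertex of $S$ has at most $DK$ remaining backward exits. As $|S|\leq KR$, one step discards at most $DK^2R$ edges.

The supports are pairwise disjoint. Indeed, an exit $(x,y)$ of a vertex $v'$ is an exit of every vertex on the path from $x$ to $v'$. If that path met an earlier support, $(x,y)$ would already have been discarded.

Consequently, if more than $\eps n/2$ edges are discarded, the procedure produces at least $j$ fans with disjoint supports. Let $\mathcal B$ be the set of trees for which it produces at least $j$ fans.

\smallskip
\emph{Step 2: surgery.} Let $T\in\mathcal B$. In each of its first $j$ fans, select three of the $K$ exits with distinct tails. There are at least $K/D$ distinct tails in a fan, so there are at least $(K/3D)^{3j}$ selections in all.

Consider one fan, with top vertex $v$. Number the selected exits $(x_i,y_i)$, $i=1,2,3$, by non-decreasing depth of $x_i$. Let $\pi_1$ be the path from $x_1$ up to $v$. For $i=2,3$, let $\pi_i$ climb from $x_i$ and stop just before it meets an earlier path. By the numbering, $x_i$ does not lie on an earlier path. So the $\pi_i$ are non-empty and disjoint, and each has at most $R$ vertices. Let $v_i$ be the top vertex of $\pi_i$, and let $e_i$ be the oriented edge of $T$ from $v_i$ to its parent.

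View $T$ as a set of arrows, one from each vertex of $V_0$ to its parent. For every fan and every $i$, erase $e_i$, reverse the arrows inside $\pi_i$, and draw the arrow $(x_i,y_i)$. Each vertex of $V_0$ still has exactly one outgoing arrow.

The new arrows contain no cycle. To see this, put $\phi(z)=v_i$ if $z$ lies on one of the paths $\pi_i$, and $\phi(z)=z$ otherwise. Then $\phi(z)\leq z$ for all $z$. Along an unchanged arrow $\phi$ strictly decreases. Along a reversed path it is constant. Along $(x_i,y_i)$ it strictly decreases, since $\phi(y_i)\leq y_i<v\leq v_i$ by \eqref{eqBack}. Hence the new arrows form a spanning tree $T'$ oriented towards $p$.

\smallskip
\emph{Step 3: counting.} We can recover $T$ and the selected exits from $T'$ and the following data:
\begin{itemize}
\item the set of the $j$ oriented edges $e_1$, one for each fan;
\item for each fan, the lengths of $\pi_1,\pi_2,\pi_3$ and the edges $e_2,e_3$.
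\end{itemize}
Indeed, following the arrows of $T'$ from the tail of $e_i$ traces $\pi_i$ and then the exit $(x_i,y_i)$.

The head of $e_2$ lies on $\pi_1$, and that of $e_3$ lies on $\pi_1\cup\pi_2$. These paths avoid $p$. So the second item takes at most $R^3\cdot RD\cdot2RD$ values for each fan. The first takes at most
\[
\binom{2|E|}{j}\leq\Big(\frac{2eDn}{j}\Big)^j\leq\Big(\frac{4eD^2K^2R}{\eps}\Big)^j
\]
values. Comparing with the number of selections, we get
\[
\PP(T\in\mathcal B)\leq\Big(\frac{4eD^2K^2R}{\eps}\cdot2D^2R^5\cdot\frac{27D^3}{K^3}\Big)^j
=\Big(\frac{216eD^7R^6}{\eps K}\Big)^j\leq e^{-j}.\qedhere
\]
\end{proof}

\subsection{Concentration of the weight}

We need the following case of the inequality of Pemantle and Peres.

\begin{thm}\label{PemPer}\emph{\cite{PP}}
Suppose that $\Psi:\{0,1\}^E\to\mathbb R$ changes by at most $K$ when one coordinate is changed. Then, for all $a>0$,
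\[
\PP\big(|\Psi(T)-\EE\Psi(T)|\geq a\big)\leq2\exp\big(-a^2/(8K^2n)\big).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{Conc}]
Take $R=\lceil1/\eps\rceil$ and $K=\lceil2000D^7R^6/\eps\rceil$, so that $K\leq C\eps^{-7}$.

For $\omega\subset E$, consider the families of cycles of $\Gamma$ with the following properties: each cycle has length at most $R$ and exactly one edge outside $\omega$, and no edge of $\Gamma$ lies on more than $2K$ cycles of the family. Let $\Psi(\omega)$ be the maximum of $\sum1/|\gamma|$ over such families. When the state of one edge changes, a family remains admissible once we remove the at most $2K$ cycles through that edge. Each of them contributes at most $1/2$. So Theorem \ref{PemPer} applies to $\Psi$.

Suppose that $T$ satisfies the conclusion of Lemma \ref{Overlap}. Let $F\subset E\setminus T$ be the set of remaining edges, chosen as a function of $T$, and let $F_0=\{f\in F:|\gamma_f|\leq R\}$. The cycles with exactly one edge outside $T$ are the fundamental cycles. Hence $m:=\sum_{f\in F_0}1/|\gamma_f|$ satisfies
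\begin{equation}\label{eqPsi}
m\leq\Psi(T)\leq m+\eps n.
\end{equation}
Define
\[
X^-=\sum_{f\in F_0}B_f,\qquad X^+=\#\{f\in F:\ U_f<U_e\text{ for all }e\in P_f\}.
\]
Then $X^-\leq X\leq X^++\eps n$. Moreover,
\[
\EE(X^-\mid T)=m,\qquad \EE(X^+\mid T)\leq m+|E|/R\leq m+D\eps n.
\]
Changing one label changes $X^\pm$ by at most $2K$. By the bounded differences inequality \cite{McD},
\[
m-\eps n\leq X\leq m+(D+2)\eps n
\]
outside an event of conditional probability at most $2\exp(-\eps^2n/(2DK^2))$.

Put $a=\EE\Psi(T)$. Combining this with \eqref{eqPsi}, Lemma \ref{Overlap} and Theorem \ref{PemPer}, we find $c_1=c_1(D)\in(0,1]$ such that
\[
\PP\big(|X-a|>(D+3)\eps n\big)\leq6\exp(-c_1\eps^{16}n).
\]
Both $X$ and $a$ lie in $[0,Dn]$. If $n\geq\eps^{-17}$, the right-hand side is at most $6\eps/c_1$, and so $|\EE X-a|\leq C\eps n$. It follows that
\[
\PP\big(|X-\EE X|\geq C\eps n\big)\leq6\exp(-c_1\eps^{17}n).
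\]
If $n<\eps^{-17}$, this last bound is trivial. Replacing $\eps$ by $\eps/C$ and using Proposition \ref{Activity} finishes the proof.
\end{proof}

\section{Threshold Density in the Thermodynamic Limit}\label{Threshold}

\subsection{A bound uniform in the graph}

\begin{thm}\label{Main}
For every $D$ there are $C,c>0$ with the following property. Let $\Gamma$ be a finite connected graph with $n\geq2$ vertices, all of degree at most $D$. Let $t\geq0$, and let $s_0$ be any configuration with $|s_0|\leq-tn$. Then
\[
|\zeta_\tau(\Gamma,s_0)-\zeta_s(\Gamma)|\leq Ce^{-ct}.
\]
Moreover, whenever $Ce^{-ct}\leq\eps\leq1$,
\[
\PP\Big(\Big|\frac{|s_\tau|}{n}-\zeta_s(\Gamma)\Big|>\eps\Big)\leq C\exp(-c\,\eps^{17}n).
\]
\end{thm}

\begin{proof}
We have $0<M\leq Dn$, so $0<|s_\tau|\leq Dn$ by Lemma \ref{Criterion}. By enlarging $C$, we may assume that $t$ is large. Let $\kappa=2D\exp(-2t/(D^2(D+1)))$, as in the second case of Lemma \ref{Fourier}.

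Let $x\geq0$ and $k=\lfloor x\rfloor-|s_0|$, so that $k\geq tn$. Adding chips preserves non-stabilizability. Lemma \ref{Criterion} therefore gives
\[
\{|s_\tau|\leq x\}=\{s_k\text{ is not stabilizable}\}=\{M(\eta_{s_k})\leq x\}.
\]
Write $F_\tau(x)=\PP(|s_\tau|\leq x)$ and $F(x)=\mu(M\leq x)$. Applying Lemma \ref{Fourier} to this event and to its complement yields
\begin{equation}\label{eqCdf}
|F_\tau(x)-F(x)|\leq(e^{\kappa n}-1)\min\{F(x),1-F(x)\}.
\end{equation}

Let $\kappa^{1/18}\leq\eps\leq1$, and let $I=c\eps^{17}$ be the rate in Theorem \ref{Conc}. As $t$ is large, $I\geq2\kappa$. By \eqref{eqCdf}, each tail of $|s_\tau|$ is at most $e^{\kappa n}$ times the corresponding tail of $M$. The second claim follows, with the bound $Ce^{-In/2}$.

For the first claim, take $\eps=\kappa^{1/18}$ and write
\[
|\zeta_\tau-\zeta_s|\leq\frac1n\int_0^{Dn}|F_\tau(x)-F(x)|\,dx.
\]
The range $|x-\EE_\mu M|\leq\eps n$ contributes at most $2\eps$. Elsewhere the integrand is at most
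\[
C(e^{\kappa n}-1)e^{-In}\leq C\kappa n\,e^{-In/2}\leq C\kappa/I\leq C\kappa^{1/18}.\qedhere
\]
\end{proof}

\subsection{Random weak limits}\label{SubRWL}

Let $\{\Gamma_N\}$ be finite connected graphs of uniformly bounded degree whose sizes tend to infinity. They have \textbf{random weak limit} $\rho$ if $\Gamma_N$, rooted at a uniform vertex, converges locally in distribution to a rooted graph $(\Gamma,o)$ of law $\rho$. In that case the uniform spanning tree of $\Gamma_N$ converges, jointly with the graph, to the wired uniform spanning forest $\mathfrak F$ of $\Gamma$ \cite[Section 7]{AL}.

In \eqref{eqMean}, the cycles longer than $R$ contribute at most $D/R$ per vertex, and the other terms are local. Hence $\zeta_s(\Gamma_N)$ converges to
\[
\zeta_s(\rho):=\frac12\,\EE\Big[\deg(o)+\sum_{f\ni o,\ f\notin\mathfrak F}\frac1{|\gamma_f|}\Big],
\]
where $1/|\gamma_f|=0$ if $f$ joins two different trees of $\mathfrak F$.

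When $\rho$ is concentrated on $\Z^d$, we write $\zeta_s(\Z^d)$. The same argument applies to boxes of $\Z^d$ whose sides tend to infinity and whose complement is merged into a sink. Thus $\zeta_s(\Z^d)$ is the usual stationary density, and $\zeta_s(\Z^2)=17/8$ by \cite{PPR}, \cite{KW}. Theorem \ref{Main} now gives:

\begin{cor}\label{RWL}
If $\{\Gamma_N\}$ has degrees at most $D$ and random weak limit $\rho$, then for every integer $h\leq0$,
\[
\limsup_{N\to\infty}|\zeta_\tau(\Gamma_N,h)-\zeta_s(\rho)|\leq Ce^{-c|h|}.
\]
In particular, on the square tori,
\[
\lim_{h\to-\infty}\ \limsup_{N\to\infty}\Big|\zeta_\tau\big((\Z/N\Z)^2,h\big)-\frac{17}8\Big|=0.
\]
\end{cor}

\begin{rem}\rm
The Schreier graphs of the Basilica group are $4$-regular cacti with loops. Asymptotically they have $3\cdot2^{-2k-1}$ cycles of length $2^k$ per vertex, for each $k\geq1$ \cite{MN}. By Subsection \ref{Cacti}, their threshold density tends, as $N\to\infty$ and then $h\to-\infty$, to
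\[
3-\sum_{k\geq1}3\cdot2^{-2k-1}(1-2^{-k})=\frac{19}{7}.
\]
\end{rem}

\section{Stabilizability on the Infinite Lattice}\label{Zd}

\subsection{The transition for spread out laws}

In this section $d\geq2$, $\zeta_s=\zeta_s(\Z^d)$, and the constants $C,c$ depend only on $d$. Given $\sigma:\Z^d\to\Z$ and a finite set $A$, fire vertices of $A$ until the configuration is stable on $A$. Let $u_A(x)$ be the number of times $x$ fires. We call $\sigma$ \textbf{stabilizable} if $\sup_Au_A(x)<\infty$ for every $x$ (see \cite{FMR}).

\begin{thm}\label{Lattice}
There are $\beta_0,C,c>0$, depending only on $d$, with the following property. Let $(\sigma(x))_{x\in\Z^d}$ be i.i.d.\ integers with mean $\zeta$ and a finite moment of order $4d+2$. Suppose that, for some $0<\beta\leq\beta_0$,
\[
\big|\EE e^{2\pi i\theta\sigma(0)}\big|\leq\beta\qquad\text{for }\ \frac1{4d}\leq\theta\leq\frac12.
\]
If $\zeta\leq\zeta_s-C\beta^c$, then $\sigma$ is almost surely stabilizable. If $\zeta\geq\zeta_s+C\beta^c$, then almost surely it is not.
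\end{thm}

For an integer $h$, let $\zeta_c(h)$ be the supremum of those $\zeta\geq h$ for which i.i.d.\ heights of law $h+\mathrm{Poisson}(\zeta-h)$ are almost surely stabilizable. For $h<0\leq\zeta$, these laws satisfy the Fourier bound with $\beta=e^{-|h|/(2d^2)}$. This gives the conjecture in infinite volume:

\begin{cor}\label{Poisson}
For all sufficiently negative $h$, we have $|\zeta_c(h)-\zeta_s|\leq Ce^{-c|h|}$.
\end{cor}

Next, let $\psi\geq0$ be an even Schwartz function of integral $1$ whose Fourier transform $\hat\psi$ is supported in $(-\frac1{4d},\frac1{4d})$. One can take a multiple of the square of a real even Schwartz function with spectrum in $(-\frac1{8d},\frac1{8d})$. By Poisson summation,
\[
\sum_{j\in\Z}\psi(j-\zeta)e^{2\pi i\theta j}=e^{2\pi i\theta\zeta}\hat\psi(\theta)\qquad\text{for }|\theta|\leq\tfrac12.
\]
So $j\mapsto\psi(j-\zeta)$ is a probability law of mean $\zeta$, and it satisfies the hypotheses of Theorem \ref{Lattice} for every $0<\beta\leq\beta_0$.

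\begin{cor}\label{Exact}
Let the heights be i.i.d.\ with $\PP(\sigma(0)=j)=\psi(j-\zeta)$. Almost surely, $\sigma$ is stabilizable if $\zeta<\zeta_s$, and is not if $\zeta>\zeta_s$. On $\Z^2$ the transition occurs exactly at $17/8$.
\end{cor}

\subsection{Cutting a cube into blocks}

Let $Q=Q_L=\{-L,\dots,L\}^d$, with its complement merged into a sink. Functions on $Q$ are extended by zero. Let $G$ be the inverse of $-\Delta$ on $Q$, and put $g=G\mathbf 1$. Then $g(x)$ is the mean of the exit time $\mathcal T$ from $Q$ for the walk that starts at $x$ and crosses each edge at rate $1$. The martingales $|X_r|^2-2dr$ and $(X^{(1)}_r)^2-2r$ give
\begin{equation}\label{eqg}
\frac{L^2}{2d}\leq\max g\leq2L^2.
\end{equation}
Write $\|\nabla F\|_1$ for the sum of $|F(y)-F(y')|$ over all edges $yy'$ of $\Z^d$.

\begin{lem}\label{Gradient}
For all $x\in Q$, we have $\|\nabla G(x,\cdot)\|_1\leq CL$. Consequently, the sum of $G(x,\cdot)$ over any hyperplane $\{y_i=a\}$ is at most $CL$.
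\end{lem}

\begin{proof}
We have $G=\int_0^\infty p_r\,dr$, where $p_r$ is a product of $d$ kernels of the one-dimensional walk killed at $\pm(L+1)$. By the method of images, the total variation of such a kernel in its second variable is at most that of the heat kernel on $\Z$. The latter is unimodal with maximum at most $Cr^{-1/2}$. So $\|\nabla p_r(x,\cdot)\|_1\leq Cr^{-1/2}$.

The Markov property at time $r/2$ improves this bound to $Cr^{-1/2}\PP_x(\mathcal T>r/2)$. Its integral is at most $C\,\EE_x\sqrt{\mathcal T}\leq CL$. The last claim follows by summing increments along the lines orthogonal to the hyperplane.
\end{proof}

\begin{prop}\label{Green}
Let $\sigma$ be as in Theorem \ref{Lattice}, with $\beta_0$ small enough. Let $\eta\in\mathcal R_Q$ be the recurrent configuration in the class of $\sigma|_Q$. There is $0<\eps\leq C\beta^c$, independent of $L$, such that with probability $1-O(L^{-d-1})$,
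\[
\max_Q|G(\sigma-\zeta)|+\max_Q|G(\eta-\zeta_s)|\leq\eps L^2.
\]
The constant in $O(\cdot)$ may depend on $\beta$ and on the law of $\sigma$.
\end{prop}

\begin{proof}
Let $\kappa=4d\beta^{1/(2d+1)}$, $k=\lfloor\kappa^{-1/(d+18)}\rfloor$ and $\delta=1/k$. Thus $\kappa\leq\delta^{d+18}$ and $\delta\leq C\beta^c$. We let $L\to\infty$ with these parameters fixed.

By \eqref{eqg} and Lemma \ref{Gradient}, $\sum_yG(x,y)^2\leq CL^3$. The Marcinkiewicz--Zygmund inequality then bounds the $L^{4d+2}$ norm of $G(\sigma-\zeta)(x)$ by $O(L^{3/2})$. By Markov's inequality and a union bound, $\max_Q|G(\sigma-\zeta)|\leq\delta L^2$ with probability $1-O(L^{-d-1})$.

For the second term, choose $k-1$ integers that cut $\{-L,\dots,L\}$ into $k$ intervals whose lengths differ by at most one. Let $W$ be the set of points of $Q$ having a coordinate among these integers. Then $|W|=O(L^{d-1})$, and $Q\setminus W$ consists of $k^d$ boxes $B$, each with sides $(2+o(1))\delta L$. Merging $W$ with the sink turns these boxes into the blocks of a separable graph, whose recurrent configurations form the product $\prod_B\mathcal R_B$.

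We compare $\mathcal R_Q$ with this product. A recurrent configuration on $Q$ is recurrent on each $B$, by definition. Conversely, a configuration that equals $2d-1$ on $W$ and is recurrent on each $B$ passes the burning test on $Q$. Indeed, $W$ is connected to the sink and burns first, after which each block burns. Therefore, for any event $\mathcal A$ depending only on the heights in the blocks,
\[
\mu_Q(\mathcal A)\leq(2d)^{|W|}\Big(\bigotimes_B\mu_B\Big)(\mathcal A).
\]

Call $B$ \emph{bad} if the average of $\eta$ over $B$ differs from $\zeta_s$ by more than $\delta$. The $\mu_B$-mean of this average tends to $\zeta_s$, by Subsection \ref{SubRWL}. Apply the first case of Lemma \ref{Fourier} to $Q$, and Theorem \ref{Conc} to each block. For large $L$, the probability that some block is bad is at most
\[
e^{\kappa(|Q|+1)}\,(2d)^{|W|}\,k^d\,C\exp(-c\,\delta^{d+17}L^d).
\]
Since $\kappa\leq\delta^{d+18}$, this is exponentially small in $L^d$, provided $\beta_0$ is small enough.

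Suppose that no block is bad. Write $\eta-\zeta_s=f_0+f_1+f_2$, where $f_0$ is its restriction to $W$, and $f_1$ is its average on each block and zero on $W$. Then $f_2$ vanishes on $W$, sums to zero on each block, and is bounded by $2d$.

The set $W$ lies in at most $dk$ hyperplanes, so $|Gf_0|\leq CkL$ by Lemma \ref{Gradient}. Since $|f_1|\leq\delta$, we have $|Gf_1|\leq2\delta L^2$. Finally, let $\bar G_B$ be the average of $G(x,\cdot)$ over $B$. The $\ell^1$ Poincar\'e inequality on each box gives
\[
|Gf_2(x)|\leq2d\sum_B\sum_{y\in B}|G(x,y)-\bar G_B|\leq C\delta L\,\|\nabla G(x,\cdot)\|_1\leq C\delta L^2.
\]
The proposition follows with $\eps=C\delta$.
\end{proof}

\subsection{From cubes to the whole lattice}\label{Descent}

Put $w=G(\sigma-\eta)$. This function vanishes outside $Q$ and satisfies $\sigma+\Delta w=\eta$ on $Q$. It is integer-valued, because $\sigma|_Q$ and $\eta$ lie in the same class. On the event of Proposition \ref{Green},
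\begin{equation}\label{eqw}
|w-(\zeta-\zeta_s)g|\leq\eps L^2.
\end{equation}

\begin{lem}\label{Sandwich}
Let $H=-\min_{\Z^d}w\geq0$. Then $u_Q\geq w$. Moreover, if $A$ is finite and $u_A\leq H$ on the outer boundary of $Q$, then $u_A\leq H+w$ on $Q$.
\end{lem}

\begin{proof}
Suppose that $u_Q-w$ has a negative minimum, and let $S\subset Q$ be the set where it is attained. For $x\in S$ we have $\Delta(u_Q-w)(x)\geq2d-\deg_S(x)$. The configuration $\eta+\Delta(u_Q-w)=\sigma+\Delta u_Q$ is stable on $Q$, so $\eta(x)<\deg_S(x)$ for all $x\in S$. This contradicts the recurrence of $\eta$.

The second claim is Lemma \ref{LAP}, applied to the set $Q$ and to $v=H+w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lattice}]
Fix a point $z\in Q_L$ at which $g$ is maximal. Call it the \emph{anchor} of $Q_L$, and let it move with the cube under translations. Let $\mathcal E_L$ be the event that \eqref{eqw} holds for every translate of $Q_L$ whose anchor lies in $Q_L$. Its probability is $1-O(1/L)$. By the Borel--Cantelli lemma, there is almost surely $j_0$ such that $\mathcal E_L$ holds for all $L=4^j$ with $j\geq j_0$. Below, $L$ takes these values only.

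Suppose first that $\zeta\geq\zeta_s+66d\eps$. Let $Q$ be the translate anchored at the origin. By Lemma \ref{Sandwich}, \eqref{eqg} and \eqref{eqw},
\[
u_Q(0)\geq w(0)\geq32\eps L^2.
\]
Letting $L\to\infty$ shows that $\sigma$ is not stabilizable.

Suppose now that $b:=\zeta_s-\zeta\geq66d\eps$. We claim that, for every finite $A$,
\begin{equation}\label{eqDescent}
\max_{Q_{4L}}u_A\leq2\eps(4L)^2\quad\Longrightarrow\quad\max_{Q_L}u_A\leq2\eps L^2.
\end{equation}
Let $x\in Q_L$, and let $Q$ be the translate anchored at $x$. Its outer boundary lies in $Q_{4L}$. By \eqref{eqw},
\[
|H-b\max g|\leq\eps L^2\qquad\text{and}\qquad w(x)\leq-b\max g+\eps L^2.
\]
In particular $H\geq32\eps L^2$, by \eqref{eqg}. Under the hypothesis of \eqref{eqDescent}, Lemma \ref{Sandwich} therefore applies, and gives $u_A(x)\leq H+w(x)\leq2\eps L^2$. This proves the claim.

For a given finite $A$, the function $u_A$ is bounded, so the hypothesis of \eqref{eqDescent} holds for all large $j$. Descending one scale at a time, we obtain $u_A\leq2\eps\cdot16^j$ on $Q_{4^j}$ for every $j\geq j_0$. This bound does not depend on $A$, so $\sigma$ is stabilizable.
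\end{proof}

\end{document}
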